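# Supersonic potential flow past an arbitrary body

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the existence of a steady plane potential flow past an *arbitrary smooth body* placed in a uniform supersonic stream, for every Mach number larger than one and every adiabatic exponent $1<\gamma<2$. The flow is a weak solution with bounded velocity, satisfies the slip condition, and has compressive shocks. It *coincides with the incoming stream* ahead of a line at finite distance from the body, although subsonic zones, stagnation and vacuum are allowed. The proof uses an infinite family of conservation laws written in the frame of the fluid. From them we construct a determinant which compensates for the failure of the relative entropy to be positive at subsonic states.

## 1. Introduction

### 1.1 Steady flow past a body

**The blunt-body problem.** We study the steady irrotational motion of a polytropic gas outside a bounded body $\mathcal O\subset\mathbb R^2$ which meets a uniform supersonic stream. With the stagnation density and the cavitation speed normalized to one, the velocity $u=\nabla\varphi$ satisfies
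$$\operatorname{div}\big(R(|u|)u\big)=0,\qquad R(q)=(1-q^2)^{1/(\gamma-1)}.\tag{1.1}$$
One expects a bow shock, with undisturbed gas ahead of it and a subsonic zone behind it. Constructing such a flow for a given body is a classical problem [7]. The equation is elliptic wherever the flow is subsonic, and that region is unknown. Hence no domain-of-dependence argument shows that the body is not felt far upstream.

**Main purpose.** We solve this problem in the class of weak solutions. The central point is a bound on the distance to which the disturbance extends upstream. It requires no smallness, symmetry or convexity of the body.

**The method of currents.** We transfer two ideas from the construction by Le Floch and LeFloch [14] of conservation laws, or *currents*, for relativistic fluids. First, in the frame of the fluid the symmetry group acts on currents by translation, so that they are described by ordinary differential equations in a Fourier parameter. Second, genuine nonlinearity couples their characteristic components with a positive coefficient. Here rotations replace Lorentz boosts, and the equations are of mixed type.

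### 1.2 Main contributions

The closest earlier results are the following.

- Morawetz [16, 17] proved convergence of approximate solutions of (1.1), *assuming* that they avoid stagnation and vacuum and have bounded flow angle. Chen, Slemrod and Wang [6] removed the assumption on vacuum for $\gamma<3$. See [13] for another conditional approach, and [4] for flows that are at most sonic.
- Chen, Giron and Schulz [5] treated a supersonic stream over a bump for $\gamma=3$. Their flow is everywhere supersonic, and satisfies an inequality in place of the slip condition.
- Bae and Xiang [2] constructed a detached shock ahead of a rounded infinite wedge at large Mach number. See Elling [12] for recent work on bow shocks of weak type.

Theorem 2.1 covers every bounded smooth body and every supersonic stream, for all the exponents of ideal gases.

Several ingredients are borrowed. The separated solutions go back to Chaplygin [3], and the entropy inequality to [19, 6]. The use of exponential currents and of a three-term identity follows DiPerna [10] and Serre [20]. The subsonic and vacuum cases of the reduction adapt [4] and [9]. Our viscous model is a steady version of the type studied in [22], and the relative entropy method is that of [8].

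### 1.3 Organization of this paper

Section 2 states the result. In Section 3 we construct the currents, and in Section 4 we prove two rigidity properties for measures. In Section 5 we construct viscous flows in a wind tunnel. In Section 6 we bound the upstream influence and pass to the limit.

## 2. Main result

### 2.1 Notation and statement

We write $u=q(\cos\theta,\sin\theta)$, $u^\perp=(-u_2,u_1)$ and $V\times V'=V_1V_2'-V_2V_1'$. The Mach number is given by $M^2=-qR'/R$, and $M=1$ at the sonic speed $q_*$. We set
$$\sigma=\int_{q_*}^q\frac{R}{q}\,dq,\qquad K=\frac{1-M^2}{R^2},\qquad P=\int_0^\sigma K\,d\sigma .$$
Genuine nonlinearity is expressed by $dK/dq=-(\gamma+1)M^4/(qR^2)<0$. Observe that $K\le1$, and that $RP\to-1$ as $q\to1$.

**Theorem 2.1 (Supersonic flow past a body).** *Let $1<\gamma<2$ and $u_\infty=(q_\infty,0)$ with $q_*<q_\infty<1$. Let $\Omega$ be the exterior of a smooth Jordan curve $\partial\mathcal O$. There exists a Lipschitz function $\varphi$ on $\Omega$ such that $u=\nabla\varphi$ satisfies $|u|\le1$ and the following properties.*

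- ***Equation and slip condition.*** *One has $\int_\Omega R(|u|)u\cdot\nabla\chi=0$ for all $\chi\in C_c^\infty(\mathbb R^2)$.*
- ***Undisturbed upstream region.*** *For some $\ell$ and $C$ depending only on $\gamma,q_\infty,\mathcal O$,*
$$u=u_\infty\ \text{ in }\{x_1<-\ell\},\qquad\int_{\Omega\cap\{x_1<t\}}|u-u_\infty|^2\le C(1+t_+).\tag{2.1}$$
- ***Admissibility.*** *The currents $Q_n(u)$, $n\in\mathbb N$, of Section 3 have finite measures as divergences. On every open set where $u\cdot e\ge c>0$ and $R(|u|)\ge c$ for a fixed vector $e$,*
$$\operatorname{div}\big(\theta u^\perp+PRu\big)\ge0,\tag{2.2}$$
*with $\theta$ measured in the half-plane around $e$. At $\mathcal H^1$-almost every approximate jump point with non-zero mass flux, the density increases in the direction of the flow.*

We assert neither uniqueness nor regularity of the shock front.

### 2.2 Standard tools

Besides linear elliptic theory, we use three results.

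- **Div–curl lemma** [18, 21]. If $V_k,V_k'$ are bounded in $L^\infty$ and their divergences are bounded as measures, then weak limits commute with $V_k\times V_k'$.
- **Renormalization** [11, 15]. If $\rho\in L^\infty$, $u\in W^{1,2}$ and $\operatorname{div}(\rho u)=0$, then $\operatorname{div}(G(\rho)u)=(G-\rho G')\operatorname{div}u$ for $G\in C^1$. A zero normal flux is preserved.
- **Stoïlow factorization** [1]. A non-constant planar quasiregular map is a holomorphic function of a quasiconformal map. It is thus open, has positive local degree and a.e. non-zero Jacobian. When it is injective, Carathéodory's extension theorem applies to it.

## 3. Currents in the fluid frame

### 3.1 Fourier branches

**The current equations.** We let $U=(q,\theta)$ range over $\mathcal S=(0,1]\times\mathbb R$, so the angle is not reduced modulo $2\pi$. A field $Q(U)=A\,Ru+B\,u^\perp$ is a *current*, that is, divergence-free along smooth solutions, if
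$$A_\sigma=KB_\theta,\qquad B_\sigma=-A_\theta .$$
One has $Q\times Q'=Rq^2(AB'-A'B)$. At the vacuum $q=1$, such products are understood as limits. The *separated* currents are
$$Q=e^{i\xi\theta}(ih\,Ru+f\,u^\perp),\qquad f_\sigma=\xi h,\quad h_\sigma=\xi Kf.\tag{3.1}$$
For $\xi\notin\{-1,-2,\dots\}$, a power series in $q^2$ gives the solution with $(f,h)\sim q^\xi(1,1)$ at $q=0$. We call the corresponding current $Q_\xi$. In particular $Q_0=u^\perp+iRu$. For $\xi\notin\mathbb Z$, every current (3.1) is a combination of $Q_\xi$ and $\overline{Q_{-\bar\xi}}$.

**Behavior at vacuum.** The functions $\alpha=iRqh$, $\beta=qf$ and $T=\alpha+i\xi\beta$ of $q$ satisfy
$$q\beta'=\beta-i\xi\alpha,\qquad q\alpha'=(1-M^2)T,\qquad (T/R)'=\frac{T+i\xi\beta+\xi^2\alpha}{qR}.\tag{3.2}$$
Since $R$ decreases, Gronwall's lemma bounds $\beta$ and $T$ up to $q=1$. Since $\gamma<2$, the last equation then gives $T=O(1-q)$. Hence $\alpha,\beta$ are Lipschitz near $q=1$, and $Rh=-\xi f$ there. With $\zeta=\theta-i\log q$ we can therefore write
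$$Q_\xi=q\,e^{i\xi\zeta}\,V(\xi,U),\tag{3.3}$$
where $V$ is holomorphic in $\xi$ and bounded in $U$, locally uniformly in $\xi$. For $\xi\ge0$ we set $Q_\xi=0$ at $q=0$.

We write $\Pi(Q)=Q\times\bar Q/(2i)$ and $\Gamma=i\mathbb R\cup\big(i+(-\infty,0]\big)$.

**Lemma 3.1 (A positive combination).** *For each $\xi_*\in\Gamma$ there are finitely many $c_j\in\mathbb R$ and $\tau_j\ge0$ such that*
$$\sum_jc_j\Pi(Q_{\xi+\tau_j})\ge|qe^{i\xi\zeta}|^2\qquad\text{for all $\xi$ near }\xi_*.$$
*For $\xi_*=0$ the $\tau_j$ can be chosen rational.*

*Proof.* We have $\Pi(Q_\xi)=|e^{i\xi\theta}|^2Rq^2\operatorname{Re}(h\bar f)$. For imaginary $\xi$, (3.1) gives $\operatorname{Re}(h\bar f)\equiv1$. At $q=1$ we have $R\operatorname{Re}(h\bar f)=-|f|^2\operatorname{Re}\xi$, and $f|_{q=1}$ is a non-zero meromorphic function of $\xi$.

Thus, for imaginary $\xi_*$, the combination $\Pi(Q_{\xi_*})-\delta\Pi(Q_{\xi_*+\tau})$ is bounded below by a positive multiple of $|qe^{i\xi_*\zeta}|^2$, for a suitable rational $\tau>0$ and small $\delta$. If $\operatorname{Re}\xi_*<0$, then $\Pi(Q_{\xi_*})$ has the required bound near $q=0$, and we add a large multiple of the combination built at $i$. After division by $|qe^{i\xi\zeta}|^2$, all terms are continuous in $\xi$ and $q\in[0,1]$. ∎

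### 3.2 Growth at large frequency

**The subsonic branch.** For real $\xi\ge1$, let $S_\xi$ be the current (3.1) with $(f,h)=(1,0)$ at $\sigma=0$, and put $g=-h$.

**Lemma 3.2 (Subsonic growth).** *On $\sigma\le0$, the functions $f,g$ are non-increasing and $0\le g\le f$. Given $\sigma_1<\sigma_2<0$, there is $c>0$ such that $g\ge cf$ and $f\ge\frac12e^{c\xi}f(\sigma_2)$ on $\sigma\le\sigma_1$. On $\sigma\ge0$ one has $|f|+|Rg|\le e^{o(\xi)}$.*

*Proof.* The first assertions follow by comparison with constant coefficients, since $K(\sigma_2)\le K\le1$ for $\sigma\le\sigma_2$. On $[0,\delta]$ the solution grows at most like $e^{C\delta\xi}$. For $\sigma\ge\delta$ the quantity $f^2+h^2/|K|$ decreases, and $|h|\le|h(\delta)|+\xi|P|\sup|f|$. ∎

**The supersonic branches.** On $\sigma\ge0$ we set $k=-K$, $s=\sigma(1)-\sigma$ and $y=\int_0^s\sqrt k\,ds\in[0,Y]$. The Riemann invariants are $w=\theta+y$ and $z=\theta-y$. For real $\kappa$ we define two separated currents:
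$$I_\kappa=e^{\kappa\theta}(a_\kappa Ru+b_\kappa u^\perp),\qquad \partial_sa=\kappa kb,\quad \partial_sb=\kappa a,\quad (a,b)|_{s=0}=(1,0),$$
$$\tilde I_\kappa=e^{-\kappa\theta}(\tilde a_\kappa Ru+\tilde b_\kappa u^\perp),\qquad \partial_\sigma\tilde a=\kappa k\tilde b,\quad \partial_\sigma\tilde b=\kappa\tilde a,\quad (\tilde a,\tilde b)|_{\sigma=0}=(0,1).$$
The first exists because $ks$ is integrable at $s=0$. It vanishes at vacuum.

**Lemma 3.3 (Supersonic growth).** *For $\kappa\ge1$, $\delta>0$ and $\sigma\ge0$,*
$$0\le\sqrt k\,b_\kappa\le a_\kappa\le e^{\kappa y},\qquad c_\delta e^{\kappa(y-\delta)}\le \frac{b_\kappa}{\kappa s}\le e^{\kappa y},\tag{3.4}$$
$$0\le\tilde a_\kappa\le\sqrt k\,\tilde b_\kappa,\qquad R\tilde a_\kappa\le C\kappa\tilde b_\kappa,\qquad c_\delta e^{\kappa(Y-y-\delta)}\le\tilde b_\kappa\le e^{\kappa(Y-y)},\tag{3.5}$$
$$a_\kappa b_{2\kappa}-a_{2\kappa}b_\kappa\ge\frac{b_\kappa b_{2\kappa}}{6\kappa^2s}.\tag{3.6}$$
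*If $y\le Y-\delta$, then also*
$$R(\tilde b_\kappa\tilde a_{2\kappa}-\tilde b_{2\kappa}\tilde a_\kappa)\ge c_\delta e^{3\kappa(Y-y-\delta)}.\tag{3.7}$$

*Proof.* **1.** *Positive coupling.* As in [14], the characteristic components $p_\pm=a\pm\sqrt k\,b$ satisfy
$$\partial_yp_\pm=\pm\kappa p_\pm+\Lambda(p_\mp-p_\pm),\qquad 2\Lambda=-\partial_y\log\sqrt k=\frac{(\gamma+1)M^4}{2(M^2-1)^{3/2}}\ge1 .$$
The ratio $r=\sqrt k\,b/a$ starts from zero and solves $r_y=\kappa(1-r^2)-2\Lambda r$. Hence $0\le r\le1-1/(2\kappa+1)$. Since $a_y=\kappa ra$, the function $a$ increases and $a\le e^{\kappa y}$.

As $p_-\ge0$, we have $\partial_yp_+\ge(\kappa-\Lambda)p_+$. Integrating on $[\delta,Y-\delta]$ gives $a\ge c_\delta e^{\kappa(y-2\delta)}$ on $[0,Y]$. Since $b/(\kappa s)$ is the mean of $a$ over $(0,s)$, we obtain (3.4) after renaming $\delta$. The components $\tilde b\pm\tilde a/\sqrt k$ solve the same system in the variable $Y-y$. Together with $\tilde a\le\kappa|P|\tilde b$, this gives (3.5).

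**2.** *The determinants.* The $s$-derivative of the left side of (3.6) is $\kappa a_\kappa a_{2\kappa}(1-r_\kappa r_{2\kappa})\ge a_\kappa a_{2\kappa}/3$. Chebyshev's inequality for the increasing functions $a_\kappa,a_{2\kappa}$ gives (3.6). Likewise, the $\sigma$-derivative of the bracket in (3.7) is at least $k\tilde b_\kappa\tilde b_{2\kappa}/3$. We integrate it over the range where $y$ exceeds its final value by at most $\delta/2$. On that range $R\int k\,d\sigma\ge c_\delta$, with $R$ evaluated at the final point, because $RP\to-1$. ∎

## 4. Rigidity of measures

Let $\mathcal E$ be the complex span of the $Q_\xi$ and $\bar Q_\xi$ with $\xi\ge0$. These currents are bounded, and they will be the only ones estimated along viscous flows.

### 4.1 Continuation to complex frequencies

**Proposition 4.1 (Exponential moments).** *Let $\mu$ be a finite positive measure on $\mathcal S$ and let $\mathcal K\subset(0,1)\times\mathbb R$ be compact. Put $[\![Q]\!]=\|Q\|_{L^1(\mu)}+\|Q\|_{C^2(\mathcal K)}$, and suppose that*
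$$\Big|\int Q\times Q'\,d\mu\Big|\le C[\![Q]\!]\,[\![Q']\!]\qquad(Q,Q'\in\mathcal E).\tag{4.1}$$
*Then $q^pe^{\kappa\theta}\in L^1(\mu)$ for all real $p,\kappa$. Moreover, every separated current with $\xi\notin\mathbb Z$ belongs to the closure $\mathcal X$ of $\mathcal E$ in $L^2(\mu)\cap C^2(\mathcal K)$.*

*Proof.* **1.** *A uniform gain.* The bound (4.1) extends to $\mathcal X$. Let $\xi\in\Gamma$ be near $\xi_*\in\Gamma$. Suppose that $F=qe^{i\xi\zeta}\in L^2(\mu)$ and that $Q_{\xi+t}\in\mathcal X$ for all $t\ge0$. We claim that $Fe^{r|\zeta|}\in L^2(\mu)$, with $r>0$ independent of $\xi$.

With the $\tau_j$ of Lemma 3.1, write $Q_{\xi+\tau_j+t}=Fe^{it\zeta}V_j(t)$. By (3.3), $V_j$ is holomorphic and bounded for $|t|\le1/2$. Let $Z_{j,n}\in\mathcal X$ be the $n$-th forward difference quotient at $t=0$, with step $\delta\le1/(4n)$, divided by $n!$. Put $X=(e^{i\delta\zeta}-1)/\delta$. Since $\operatorname{Im}\zeta\ge0$, we have $|X|\le|\zeta|$. Leibniz's rule and Cauchy's estimates give
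$$\Big|Z_{j,n}-\frac{FX^n}{n!}V_j(0)\Big|\le C|F|\sum_{l=1}^n\frac{4^l|X|^{n-l}}{(n-l)!},\qquad\|Z_{j,n}\|_{C^2(\mathcal K)}\le C4^n .$$
Set $m_n=\|FX^n\|_{L^2}/n!$ and $e_n=\sum_{l=1}^n4^lm_{n-l}$. Lemma 3.1 and (4.1) yield
$$m_n\le C\big(\|FX^n\|_{L^1}/n!+e_n+4^n\big).$$
Furthermore,
$$\|FX^n\|_{L^1}/n!\le\mu(|\zeta|>t)^{1/2}m_n+t^n\|F\|_{L^1}/n!.$$
Choosing $t$ large, we obtain $m_n\le C_1e_n+C_24^n$, where $C_1$ is independent of $\xi$. By induction $m_n\le C_2\big(4(1+C_1)\big)^n$. We let $\delta\to0$ and sum over $n$ to obtain the claim.

**2.** *Continuation.* The set $\mathcal G=\{\xi:qe^{i\xi\zeta}\in L^2(\mu)\}$ is convex and stable under adding positive reals. By Step 1 with $\xi=0$, its interior contains $[0,\infty)$. Away from the poles, $\xi\mapsto Q_\xi$ is holomorphic on this interior, and it takes values in $\mathcal X$ for $\xi>0$. It therefore does so throughout. By Step 1, $\Gamma\cap\operatorname{int}\mathcal G$ is closed in $\Gamma$, hence equal to $\Gamma$. Convexity gives $\mathcal G=\mathbb C$. ∎

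### 4.2 Tartar's relation

**Proposition 4.2 (Reduction).** *Let $\mu\ne0$ be a positive measure on $\mathcal S$ of mass at most one, such that*
$$\int Q\times Q'\,d\mu=\int Q\,d\mu\times\int Q'\,d\mu\qquad(Q,Q'\in\mathcal E).\tag{4.2}$$
*Then $\mu$ is a unit Dirac mass.*

*Proof.* By Proposition 4.1, the relation (4.2) holds on $\mathcal X$. Let $[Q,Q']$ denote its common value, and put $d\lambda=Rq^2d\mu$. As the brackets are determinants of plane vectors,
$$[Q^0,Q^2][Q^1,Q^3]=[Q^0,Q^1][Q^2,Q^3]+[Q^0,Q^3][Q^1,Q^2].\tag{4.3}$$

**1.** *The case $\lambda=0$.* At vacuum, $Q_\xi$ is a multiple of $e^{i\xi\theta}(u^\perp-i\xi u)$, non-zero except for isolated $\xi$. So (4.2) holds for these fields for all $\xi\ge0$. Pairing each with its conjugate gives
$$(1-\xi)^2\Delta(\xi+1)=(1+\xi)^2\Delta(\xi-1),\qquad\Delta(t)=\mu(\mathcal S)-\Big|\int e^{it\theta}d\mu\Big|^2 .$$
At $\xi=1$ we find $\mu(\mathcal S)=1$. Moreover $\Delta(t)/t^2$ is periodic for $t>0$ and tends to zero. Hence $\Delta\equiv0$ and $\mu$ is a Dirac mass.

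**2.** *The case $\lambda(\sigma<0)>0$.* Let $\mathbb E$ be the mean with respect to $\lambda/\lambda(\mathcal S)$, and extend $f,g$ of Lemma 3.2 by zero to $\sigma\ge0$. We apply (4.3) to $Ru,u^\perp,S_\xi,\bar S_\xi$, with $\xi\notin\mathbb Z$. By Lemma 3.2,
$$\mathbb E(fg)\le|\mathbb E(fe^{i\xi\theta})|\,|\mathbb E(ge^{i\xi\theta})|+e^{o(\xi)}(1+\mathbb Ef).\tag{4.4}$$
Suppose that $\sigma$ is not $\lambda$-a.e. constant. Choose $\sigma_1<\sigma_2<0$ such that $\lambda$ charges both $\{\sigma<\sigma_1\}$ and $\{\sigma>\sigma_2\}$. Since $f,g$ are monotone in the same direction, for large $\xi$ we have
$$\mathbb E(fg)-\mathbb Ef\,\mathbb Eg\ge c\,\mathbb E(f^2\mathbf 1_{\sigma<\sigma_1})\ge c'(\mathbb Ef)^2 .$$
This contradicts (4.4), because $\mathbb Ef$ grows exponentially. So $\sigma$ is constant, and (4.4) gives $|\mathbb Ee^{i\xi\theta}|\to1$. By Wiener's theorem $\theta$ is constant too.

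**3.** *The case where $\lambda\neq0$ is carried by $\sigma\ge0$.* We apply (4.3) to $Ru,I_\kappa,I_{2\kappa},\tilde I_\kappa$. By (3.4) and (3.5), the first product on the right is non-negative, and $[I_\kappa,\tilde I_\kappa]\le Ce^{\kappa Y}$. With $B=e^{2\kappa\theta}b_{2\kappa}$, the bounds (3.4)–(3.6) give
$$\int e^{-\kappa w}d\lambda\int Be^{\kappa w}d\lambda\le C_\delta\,\kappa\,e^{2\kappa\delta}\int B\,d\lambda .$$
Let $w_1,w_2$ belong to the $\lambda$-essential range of $w$. By (3.4), the proportion of $B\,d\lambda$ in $\{w<w_2-2\delta\}$ tends to zero as $\kappa\to\infty$. Hence $w_2-w_1\le5\delta$, so $w$ is constant. By the symmetry $\theta\mapsto-\theta$, so is $z$.

**4.** *Conclusion.* In the last two cases, $\mu$ is an atom of mass $m>0$ plus a measure on the vacuum. The currents $Ru$ and $I_\kappa$ vanish at vacuum. For small $\kappa\ne0$ they are independent at the atom. Thus (4.2) gives $m=m^2$. ∎

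**Finite covers.** No bound on the flow angle will be available. We therefore use the compact spaces $\mathcal S_N$ obtained from $[0,1]\times\mathbb R/2\pi N\mathbb Z$ by collapsing $\{q=0\}$ to a point.

We also use the *packets* $Q^\chi=\int\chi(\xi)Q_\xi\,d\xi$, with $\chi\in C_c^\infty(0,\infty)$. They satisfy $|Q^\chi|\le Cq(1+|\theta|)^{-2}$. By Poisson summation, their Riemann sums with step $1/N$ are their periodizations. These converge to $Q^\chi$ uniformly on $|\theta|\le\pi N$, and smoothly on compact subsets of $(0,1)\times\mathbb R$. Every element of $\mathcal E$ is a bounded pointwise limit of combinations of packets and their conjugates, with the same smooth local convergence.

**Corollary 4.3 (Reduction on finite covers).** *Let $\nu_N$ be probability measures on $\mathcal S_N$, compatible with the projections. If each $\nu_N$ satisfies (4.2) for the frequencies $\xi\in\mathbb N/N$, then each is a Dirac mass.*

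*Proof.* We may assume $\int q\,d\nu_1>0$, and let $N$ run through the factorials. By Lemma 3.1 and (4.2), $\sum_j|\int Q_{\xi+\tau_j}d\nu_N|^2\ge c$ for small $\xi\in\mathbb N/N$. For a suitable $\chi\ge0$ it follows that
$$\frac1N\sum_\xi\chi(\xi)\Big|\int Q_\xi\,d\nu_N\Big|^2\ge c'.$$
By Poisson summation, the left side is at most $C\iint qq'(1+\operatorname{dist}(\theta,\theta'))^{-2}d\nu_N\,d\nu_N$. After a rotation, which preserves (4.2), we thus have $\int q(1+|\theta|)^{-2}d\nu_N\ge c''$, with $|\theta|\le\pi N$.

A vague limit $\mu$ on $\mathcal S$ is then non-zero. It satisfies (4.2) for packets, hence on $\mathcal E$. So it is a unit Dirac mass, and projecting to a fixed cover gives the result. ∎

### 4.3 A coercive determinant

**The relative entropy.** Let $U_\infty=(q_\infty,0)$, and fix $\delta_0>0$ with $[q_\infty-\delta_0,q_\infty+\delta_0]\subset(q_*,1)$. On $\mathcal S$ or $\mathcal S_N$ we set $d=\min\{\delta_0,\operatorname{dist}(\cdot,U_\infty)\}$. We define the bounded function
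$$\eta=Rq^2\Big(P(q_\infty)+\frac1{R(q_\infty)}-P(q)\Big)-q_\infty u_1.\tag{4.5}$$
With $j=Rq$, the quotient $\eta/(Rq^2)$ vanishes at $U_\infty$. Its $q$-derivative on $\theta=0$ is $-j'(q-q_\infty)/j^2$, and its angular part is $q_\infty(1-\cos\theta)/j$. Since $j'(q_\infty)<0$, we have
$$|\eta|\le Cd^2,\qquad \eta\ge c_0d^2-C_0d^3 .$$
However, $\eta$ is negative at some subsonic states. The next result repairs this.

**Proposition 4.4 (Coercivity).** *There are $N$, $c>0$ and finitely many real currents $V_i,V_i'$ on $\mathcal S_N$, each in $\mathcal E$ up to a constant vector, such that*
$$|V_i|+|V_i'|\le Cd^2,\qquad\eta+\sum_iV_i\times V_i'\ge c\,d^2.\tag{4.6}$$

*Proof.* **1.** *Duality.* The 1-jet of a current at $U_\infty$ is determined by $(A,B,A_\theta,B_\theta)$. For $I_\kappa$ it equals $(a,b,\kappa a,\kappa b)$, where $a$ is even and $b$ is odd in $\kappa$. By (3.4) and (3.6), $b/a$ stays between two positive constants along $\kappa=2^n$. So these jets span $\mathbb R^4$. By Proposition 4.1 with $\mu=0$, the jets of real packets span $\mathbb R^4$ as well.

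Let $\mathcal V_N$ consist of the real currents with zero 1-jet at $U_\infty$ spanned by constants and by $Q_\xi,\bar Q_\xi$ with $\xi\in\mathbb N/N$, $\xi\le N$. It suffices to find, for some $N$, a sum $\sum V_i\times V_i'\ge d^3-\tau d^2$ with factors in $\mathcal V_N$, where $\tau=c_0/(2C_0)$.

Suppose there is none. By separation of convex sets, there are positive measures $\mu_N$ with $\int d^2d\mu_N=1$ and $\int d^3d\mu_N\ge\tau/2$ for which $|\int V\times V'd\mu_N|\le N^{-1}\|V\|_\infty\|V'\|_\infty$ on $\mathcal V_N$.

We pass to the limit in the one-point compactification of $\mathcal S$. We obtain a measure $\mu$ on $\mathcal S\setminus\{U_\infty\}$ with $\int d^2d\mu<\infty$, and a mass $m_\infty$ at infinity, not both zero. Together they annihilate $V\times V'$ whenever $V,V'$ are packets plus constants with zero 1-jet. Concentration at $U_\infty$ does not contribute, as $V\times V'=O(d^4)$.

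Let $\mathcal K$ be a small closed disc around $U_\infty$, let $\mu'$ be the restriction of $\mu$ to its complement, and write $\|\cdot\|=\|\cdot\|_{C^2(\mathcal K)}$. Let $J_1,\dots,J_4$ be real packets whose jets form a basis. Subtracting combinations of them from $Q,Q'\in\mathcal E$, we obtain
$$\Big|\int Q\times Q'd\mu'\Big|\le C\|Q\|\|Q'\|+C\sum_l\int\big(\|Q\||Q'\times J_l|+\|Q'\||Q\times J_l|\big)d\mu'.\tag{4.7}$$
So Proposition 4.1 applies to $\mu'$. By continuity, $\int V\times V'd\mu=0$ for all $V,V'\in\mathcal X$ with zero 1-jet. Hence (4.7) holds on $\mathcal X$, and the $J_l$ may be replaced by four of the currents $I_\kappa$.

**2.** *No subsonic mass.* Suppose $\mu(\sigma<\sigma_1)>0$ with $\sigma_1<0$. Take $S_\xi,\bar S_\xi$ in (4.7). By Lemma 3.2, the quantity $X=\int_{\sigma<\sigma_1}q^2f^2d\mu$ satisfies $X\le e^{o(\xi)}(1+\sqrt X)$. But $X$ grows exponentially, a contradiction.

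**3.** *Upper bound on $w$.* Let $w_\infty=w(U_\infty)$, and choose $\mathcal K$ inside $\{|w-w_\infty|\le\delta\}$. Take $I_\kappa,I_{2\kappa}$ in (4.7), with the $J_l$ from the same family. By (3.4),
$$|I_\kappa\times J_l|\le C\kappa\,Rq^2s\,e^{\kappa w+C|\theta|}.$$
By (3.6) and Hölder's inequality, $X=\int Rq^2s\,e^{3\kappa(w-w_\infty)}d\mu'$ satisfies
$$X\le C_\delta e^{C\delta\kappa}(1+X^{2/3}).\tag{4.8}$$
Letting $\kappa\to\infty$ and then $\delta\to0$, we find $w\le w_\infty$ $\mu$-a.e. off the vacuum. By symmetry $z\ge z(U_\infty)$ there. In particular $y\le y(U_\infty)<Y$ on the support of $\mu$.

**4.** *Lower bound on $w$.* Now take $\tilde I_\kappa,\tilde I_{2\kappa}$ in (4.7), with bounded $J_l$. By (3.5) and (3.7), inequality (4.8) holds for $X=\int e^{3\kappa(w_\infty-w)}d\mu'$. Hence $w\ge w_\infty$ and $z\le z(U_\infty)$ on the whole support, which excludes vacuum. With Step 3, this gives $\mu=0$.

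Finally, take packets $Q,Q'$ having the 1-jets of the constant vectors $e_1,e_2$. The pair $Q-e_1,Q'-e_2$ gives $m_\infty=0$, a contradiction. ∎

## 5. Viscous flows in a wind tunnel

### 5.1 Existence

For large $H,L$ and $0<\varepsilon\le1$, we work in the periodic tunnel $\big(\mathbb R/L\mathbb Z\times(-H/2,H/2)\big)\setminus\overline{\mathcal O}$, with outer normal $\mathbf n$. We seek $\rho$ and $u=\nabla\varphi$, with $\varphi-q_\infty x_1$ periodic, such that
$$\operatorname{div}(\rho u)=0,\qquad\varepsilon\Delta\varphi=q^2-q_\rho^2,\qquad u\cdot\mathbf n=0,\qquad q_\rho:=(1-\rho^{\gamma-1})^{1/2}.\tag{5.1}$$
From now on, constants $C$ are independent of $\varepsilon,H,L$ unless stated otherwise.

**Proposition 5.1 (Viscous flows).** *Problem (5.1) has a solution with $\varphi\in W^{2,p}$ for all $p<\infty$, $0<\inf\rho\le\rho\le1$, and $q\le C$.*

*Proof.* **1.** *A fixed point.* Choose $\varphi_0$ with $\varphi_0-q_\infty x_1$ periodic, $\partial_{\mathbf n}\varphi_0=0$ and $|\nabla\varphi_0|\le q_1<1$. It is obtained from $q_\infty x_1$ by flattening the normal coordinate in a thin collar of $\partial\mathcal O$.

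For a continuous periodic $W$, let $\lambda_1(W)$ be the principal Neumann eigenvalue of $-\varepsilon^2\Delta+W$ on functions $Z$ with $e^{\varphi_0/\varepsilon}Z$ periodic. If $Z>0$ is the eigenfunction, then $\varphi=-\varepsilon\log Z$ solves $\varepsilon\Delta\varphi=q^2-W+\lambda_1$. Integrating this equation gives $\lambda_1\le\max W$. Testing the eigenvalue equation with $e^{2\varphi_0/\varepsilon}Z$ gives $\lambda_1\ge\min W-q_1^2$. If $\lambda_1=0$ and $|W|\le1$, the Harnack and $W^{2,p}$ estimates on balls of radius $\varepsilon$ give $q\le C$.

Fix $\delta>0$. Given a continuous function $m$ with $c_1\le m\le1$, there is by monotonicity a unique $t>0$ such that $W=1-\min(tm,2)^{\gamma-1}$ has $\lambda_1=0$. Let $m'$ be the positive periodic Neumann solution of $\delta\Delta m'=\operatorname{div}(m'\nabla\varphi)$ with maximum one. Harnack's inequality gives $m'\ge c_1$ for a suitable $c_1=c_1(\delta,H,L)$, and $m'$ is bounded in a Hölder space. Schauder's theorem provides a fixed point, and we set $\rho=tm$. Then $\rho,\varphi\in C^{2}$ up to the boundary.

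**2.** *Bounds on the density.* At a maximum of $\rho$ we have $\rho\Delta\varphi=\delta\Delta\rho\le0$, whence $\rho\le1$. Next, $r=\log\rho$ solves $\delta(\Delta r+|\nabla r|^2)=u\cdot\nabla r+\Delta\varphi$. The periodic function $\varepsilon r+2(\varphi-\varphi_0)$ satisfies the Neumann condition. At its minimum,
$$-C_\varepsilon\delta\le2u\cdot\nabla\varphi_0-q^2-q_\rho^2\le q_1^2-q_\rho^2 .$$
For small $\delta$ this bounds $r$ from below at that point, hence everywhere, uniformly in $\delta$.

**3.** *The limit $\delta\to0$.* We argue as in [15]. Along a subsequence, $\varphi_\delta\to\varphi$ in $C^1$ and $\rho_\delta\rightharpoonup\rho$, with $\operatorname{div}(\rho u)=0$. Testing with $\log\rho_\delta$ gives $\int\rho_\delta\Delta\varphi_\delta\le0$, while renormalization gives $\int\rho\Delta\varphi=0$. Hence $\limsup\int\rho_\delta^\gamma\le\lim\int\rho\,\rho_\delta^{\gamma-1}$. By strict monotonicity, $\rho_\delta\to\rho$ strongly. ∎

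### 5.2 Flow angle and dissipation

We set $G(\rho)=\log q_\rho-\rho P(q_\rho)$. This function is continuous on $[0,1]$ and satisfies $G-\rho G'=1+\log q_\rho$. The dissipation is $D=(\log q-\log q_\rho)\Delta\varphi$. By (5.1),
$$D\ge|q-q_\rho|^2/\varepsilon\ge c\,\varepsilon(\Delta\varphi)^2 .$$

**Proposition 5.2 (Dissipation estimate).** *On $\{u\ne0\}$ there is a continuous periodic angle $\theta$, which vanishes on the tunnel walls and has oscillation at most $C$ on $\partial\mathcal O$. Moreover,*
$$u^\perp\cdot\nabla\theta+\operatorname{div}\big((\log q-G(\rho))u\big)=D,\tag{5.2}$$
*and over one period*
$$\int\big(D+\varepsilon|\nabla u|^2\big)\le C.\tag{5.3}$$

*Proof.* **1.** *Streamline coordinates.* Let $\nabla\psi=\rho u^\perp$ and $\Phi=\varphi+i\psi$. The map $\exp(2\pi i\Phi/(q_\infty L))$ is single-valued and quasiregular. It sends the two walls to concentric circles with degree one, and $\partial\mathcal O$ into a concentric circle with degree zero. By the argument principle and openness, it is a homeomorphism onto an annulus slit along a circular arc.

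Thus $\Phi$ maps the unrolled tunnel onto a strip with periodic horizontal slits, all lying on one line. This line cuts the strip into two closed strips. On each, the inverse $X$ extends continuously and injectively.

**2.** *The angle.* We use Hopf's secant argument. On each of the two strips, let $\Theta(p,t)$ be the continuous argument of $X(p+t)-X(p)$, $t>0$, normalized by $\Theta(p,q_\infty L)=0$. Where $u\ne0$ we have $\partial_\varphi X=u/q^2$. So $\Theta(p,t)$ converges, as $t\to0$, to a continuous angle $\theta$ of $u$. It vanishes on the walls.

The two definitions agree on the common line away from the slits, since $\partial\mathcal O$ has winding number zero about exterior points. They also agree on the chord joining the two ends of a slit, as one sees by moving its second end to the next slit. Finally, the argument of the chords of $\partial\mathcal O$ has oscillation at most $C(\mathcal O)$. This bounds the oscillation of $\theta$ on $\partial\mathcal O$.

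**3.** *The identity.* We have $u^\perp\cdot\nabla\theta=\Delta\varphi-u\cdot\nabla\log q$. With renormalization this gives (5.2), first with both logarithms truncated from below at $-n$. The truncated right side increases to $D$ as $n\to\infty$.

Integrating by parts, with $\theta$ also truncated, we find
$$\int D=\oint_{\partial\mathcal O}(\theta-\theta_0)\,u^\perp\cdot\mathbf n\le C,$$
where $\theta_0$ is any value of $\theta$ on $\partial\mathcal O$. Lastly, $\int|\nabla u|^2$ and $\int(\Delta\varphi)^2$ differ by the boundary integral of $q^2$ times the curvature. ∎

### 5.3 Production of currents

We reflect the flow across a wall, with $\theta$ odd, and unroll it onto the cylinder $\mathcal C=\mathbb R\times\mathbb R/2H\mathbb Z$. We set $U=(\min(q,1),\theta)$. Inside the bodies, $U$ and all currents are given their free-stream values.

**Proposition 5.3 (Production estimate).** *For every $\xi\ge0$ there is a bounded field $\tilde Q_\xi$ such that $|\tilde Q_\xi-Q_\xi(U)|\le C_\xi|q-q_\rho|$ and*
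$$|\operatorname{div}\tilde Q_\xi|\le C_\xi\big(D+\varepsilon|\nabla u|^2\big)dx+C_\xi\,\mathcal H^1|_{\text{boundary of the bodies}}.$$

*Proof.* For $q>1$, we extend $\alpha$ as a constant and $\beta$ by the first equation in (3.2). We seek
$$\tilde Q=e^{i\xi\theta}\big(\tilde\alpha(\rho,q)\,u+\beta(q)\,u^\perp\big)/q .$$
By (5.1), its divergence is a combination of derivatives of $u$ with the coefficients
$$\tilde\alpha_q-\rho\tilde\alpha_\rho/q,\qquad \xi(\tilde\alpha-\alpha(q))/q,\qquad(\tilde\alpha+i\xi\beta-\rho\tilde\alpha_\rho)/q .$$
It suffices to make all three $O(|q-q_\rho|)$.

For $q\le3/4$, take $\tilde\alpha^{(1)}=\alpha+(\rho-R)qb$, where $b=T/(Rq)$. The coefficients are $(\rho-R)qb'$, $\xi(\rho-R)b$ and $0$. Both $b$ and $qb'$ are bounded.

For $q,q_\rho\ge1/8$, take $\tilde\alpha^{(2)}=\alpha(q_\rho)+(q-q_\rho)T(q_\rho)/q_\rho$. Since $\rho\,\partial_\rho q_\rho=-q_\rho/M(q_\rho)^2$, (3.2) gives $\rho\tilde\alpha^{(2)}_\rho=T(q_\rho)+O(|q-q_\rho|)$. The required bounds follow because $\alpha,\beta,T$ are Lipschitz.

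We set $\tilde\alpha=\chi(q)\tilde\alpha^{(1)}+(1-\chi(q))\hat\chi(q_\rho)\tilde\alpha^{(2)}$. Here $\chi$ drops from $1$ to $0$ on $[1/2,3/4]$, and $\hat\chi$ rises from $0$ to $1$ on $[1/8,1/4]$. The terms created by the cutoffs are again $O(|q-q_\rho|)$.

The density enters only through products of a function of $\rho$, a function of $(q,\theta)$, and $u$. Renormalization therefore justifies the computation, after a cutoff near $u=0$ whose error is at most $C\int_{0<q<\delta}|\nabla u|\to0$. ∎

**Compactness.** By Proposition 5.3 and the div–curl lemma, the Young measures of any sequence with $\varepsilon\to0$ satisfy the hypotheses of Corollary 4.3. Along a subsequence, $U$ thus converges a.e. in every $\mathcal S_N$, and $\rho\to R(|u|)$. The limit solves (1.1) with the slip condition, and $|u|\le1$.

Let $\mathfrak D$ be the weak limit of $D\,dx$. Away from the bodies, $\varepsilon|\nabla u|^2$ and $\varepsilon(\Delta\varphi)^2$ have the same weak limit, by integration by parts. Therefore
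$$|\operatorname{div}Q_\xi(U)|\le C_\xi\mathfrak D\quad\text{in the fluid},\qquad\xi\in\mathbb Q_+ .\tag{5.4}$$
The mass of $\operatorname{div}Q_\xi(U)$ on the boundary of each body is at most $C_\xi$.

## 6. The undisturbed upstream region

### 6.1 Flow in an infinite tunnel

A *window* is a set $(t,t+l)\times\mathbb R/2H\mathbb Z$, and $\langle\cdot\rangle$ denotes the mean over it.

**Lemma 6.1 (Div–curl estimates).** *Let $|V|,|V'|\le1$ on $\mathcal C$.*

- *If $V,V'$ have compact support, $L^1$ norms at most $m$, and divergences of mass at most $\delta$, then*
$$\Big|\int V\times V'\Big|\le C(\sqrt m+m/H)\,\delta.\tag{6.1}$$
- *If their divergences have mass at most $\delta$ in a window of length $l$, then*
$$|\langle V\times V'\rangle-\langle V\rangle\times\langle V'\rangle|\le C\big(\delta/H+(\delta+H)/l\big).\tag{6.2}$$

*Proof.* For compactly supported fields, the Hodge decomposition gives
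$$\int V\times V'=\int\Psi\operatorname{div}V'-\int\Psi'\operatorname{div}V,\qquad \Psi=\Delta^{-1}\operatorname{curl}V .$$
The kernel of $V\mapsto\Psi$ is bounded by $C(1/|x|+1/H)$, which proves (6.1).

For (6.2), split each field into its cross-sectional mean and a remainder. The mean of $V_1$ varies by at most $\delta/(2H)$. The remainders, truncated to the window, have divergences of mass $C(\delta+H)$. Their potentials are bounded by $CH$, since the kernel minus its cross-sectional mean has $L^1$ norm $CH$. ∎

We fix $N$ as in Proposition 4.4, and measure $d$ on $\mathcal S_N$.

**Proposition 6.2 (The far field).** *For $H$ large, let $\varepsilon\to0$ and $L\to\infty$. The limit flow on $\mathcal C$ satisfies*
$$\int_{|x_1|<l}d(U)^2=o(l)\qquad(l\to\infty).\tag{6.3}$$

*Proof.* Call a sequence of windows *quiet* if the right side of (6.2) tends to zero for each $\tilde Q_\xi$. By Corollary 4.3, the distribution of $U$ in such windows subconverges to a Dirac mass on every cover. The reflection symmetry on $\mathcal S_{2N}$ places this mass at a state $(q',0)\in\mathcal S_N$. Moreover $j(q')$ is the limit of the mass flux per unit height, which is the same through all cross-sections. Recall that $j$ is injective on $[q_\infty-\delta_0,q_\infty+\delta_0]$.

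**1.** Let $H\to\infty$, with any $L\ge H^2$ and $\varepsilon\le1$. By (5.3), the full period is quiet. Its mean velocity tends to $u_\infty$, so $\langle d^2\rangle\to0$ on it and the mass flux tends to $j(q_\infty)$.

Windows of length $H^2$ are quiet too. Hence none of them has $\langle d^2\rangle=\delta_0^2/4$ when $H$ is large. Sliding the window, we conclude that $\langle d^2\rangle<\delta_0^2/4$ on all of them.

**2.** Fix such an $H$, and let $\varepsilon\to0$, $L\to\infty$. Divide the period into windows of length about $\sqrt L$. All but a vanishing fraction are quiet. The mean velocity tends to $u_\infty$, so we can select two quiet sequences, with limits $q'\ge q_\infty$ and $q'\le q_\infty$. Both limits are within $\delta_0/2$ of $q_\infty$ and have the same mass flux. Hence the limiting flux is exactly $j(q_\infty)$.

**3.** For the limit flow, the windows $\sqrt l<\pm x_1<l$ are quiet, by (5.4). Step 1 and the value of the flux give $q'=q_\infty$. ∎

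### 6.2 Finite upstream influence

We normalize $\varphi$ to vanish at a point of $\partial\mathcal O$, so that $|\varphi|<t_0$ on the two bodies in $\mathcal C$, with $t_0$ independent of $H$. Integrals below are taken over the fluid.

**Proposition 6.3 (Upstream influence).** *For $H$ large, $E(t)=\int_{\varphi<t}d(U)^2$ satisfies*
$$E(t)=0\quad(t\le-t_1),\qquad E(t)\le C(1+t_+),$$
*where $t_1$ and $C$ are independent of $H$.*

*Proof.* By (6.3), $\varphi=q_\infty x_1+o(|x_1|)$. Put $E(s,t)=\int_{s<\varphi<t}d^2$, and let $E'$ be its a.e. derivative in $t$. Then $E(-t,t)=o(t)$, so $E'(s_n)\to0$ along some sequence $s_n\to-\infty$.

**1.** *Relative entropy across equipotentials.* We test (5.2) with $\chi(\varphi)$, where $\chi\in C_c^1(\mathbb R)$. Since $u^\perp\cdot\nabla\varphi=0$, the angle enters only through the boundary of the bodies, where its oscillation is bounded. We also have $\int\chi'(\varphi)\rho q^2=0$, and $\int\chi'(\varphi)u_1$ is a boundary term. In the limit, (4.5) gives
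$$\Big|\int\chi(\varphi)\,d\mathfrak D-\int\chi'(\varphi)\,\eta\Big|\le C\sup_{|t|\le t_0}|\chi| .$$
Thus the image of $\eta\,dx$ under $\varphi$ has a density $e(t)$ of bounded variation. Since $|e|\le CE'$, it tends to zero at $-\infty$. Consequently,
$$e(t)+\mathfrak D(\varphi<t)\le C\mathbf 1_{t>-t_0},\qquad \mathfrak D(\varphi<t)\le CE'(t)+C\mathbf 1_{t>-t_0}.\tag{6.4}$$

**2.** *A differential inequality.* We integrate (4.6) over $\{s<\varphi<t\}$. By (6.4), the integral of $\eta$ is at most $C(t+t_0)_+$.

We apply (6.1) to the fields $V_i,V_i'$ truncated to this set. As they are $O(d^2)$, their $L^1$ norms are at most $CE(s,t)$. For the same reason, the truncation adds a divergence of mass at most $C(E'(s)+E'(t))$, for a.e. $s,t$. The remaining mass is controlled by (5.4) and (6.4). With $E=E(s,t)$, we obtain
$$E\le C(t+t_0)_++C\big(\sqrt E+E/H\big)\big(E'(s)+E'(t)+\mathbf 1_{t>-t_0}\big).\tag{6.5}$$
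Let $s=s_n\to-\infty$. If $E(t)$ were infinite, (6.5) would give $E'\ge H/C$ a.e. on $(-\infty,-t_0)$, contrary to $E(-t,t)=o(t)$. So $E(t)$ is finite and satisfies (6.5) without the term $E'(s)$.

**3.** *Growth downstream.* Let $C$ be the constant in (6.5). Whenever $t>-t_0$ and $E(t)\ge C_1+2C(t+t_0)$, we have $E'+1\ge c\min(\sqrt E,H)$. Choose $C_1$ with $c\sqrt{C_1}\ge2C+2$, and require $H^2\ge C_1$. Then $E'\ge2C+1$ at such points.

Once above this line, the non-decreasing function $E$ would stay above it forever. This contradicts $E(t)=o(t)$. Hence $E(t)\le C_1+2C(t+t_0)$ for $t\ge-t_0$.

**4.** *Vanishing upstream.* For $t<-t_0$ we now have $E\le C_1\le H^2$. So (6.5) gives $E'\ge c\sqrt E$ wherever $E>0$. Therefore $E$ vanishes for $t\le-t_0-2\sqrt{C_1}/c$. ∎

### 6.3 Proof of Theorem 2.1

**1.** *The stand-off distance.* We have $\nabla\varphi=u_\infty$ on the open set $\{\varphi<-t_1\}$. Hence this set contains a half-cylinder $\{x_1<-\ell_H\}$ on whose boundary $\varphi=-t_1$. Suppose $\mathcal O\subset\{|x|<r_0\}$ and $r=\ell_H-r_0\ge1$.

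In the strip $-\ell_H<x_1<-r_0$ we have $\varphi\le r$, so the integral of $|u-u_\infty|^2$ over it is at most $Cr$. Hence there is a horizontal line $|x_2|\le C$ along which $\varphi$ increases by at least $q_\infty r/2$ across the strip. At its right end, $\varphi\le C$ by the Lipschitz bound. Thus $\ell_H\le C$. The Lipschitz bound also gives $\varphi\le C+(x_1)_+$, so (2.1) holds in the tunnel, uniformly in $H$.

We now let $H\to\infty$ along a diagonal sequence of viscous flows. By the compactness established in Section 5.3, the limit solves (1.1) in $\Omega$ with the slip condition, and it satisfies (2.1). Proposition 5.3 and (5.3) show that the divergences of the $Q_n(u)$ are finite measures.

**2.** *The entropy inequality.* Consider a disc where $u\cdot e\ge c$ and $R\ge c$. Up to constants, the injective maps $\Phi_k$ of Section 5.2 converge uniformly to a quasiregular map $\Phi$. By degree theory $\Phi$ is injective, and it is locally bi-Lipschitz.

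On a small square in the $(\varphi,\psi)$ plane, the inverses $X_k$ converge uniformly to $X$. Put $P_k=(\log q_k-G(\rho_k))/\rho_k$, and extend $R$ and $\sigma$ as constants for $q>1$. A change of variables, with Jacobian $\rho q^2$, shows that
$$\partial_\varphi X_k\to\partial_\varphi X,\qquad\sigma(q_k)\to\sigma(q),\qquad P_k\to P(q)\qquad\text{in }L^1 .$$
For fixed $k$, truncation shows that $\theta_k\in W^{1,1}$ in these variables. By (5.2) and irrotationality,
$$\partial_\psi\theta_k+\partial_\varphi P_k=\frac{D_k}{\rho_kq_k^2}\ge0,\qquad\partial_\varphi\theta_k-\partial_\psi\sigma(q_k)=\frac{(\rho_k-R(q_k))\,u_k\cdot\nabla\theta_k}{\rho_kq_k^2}.$$
Both right sides are bounded in $L^1(d\varphi\,d\psi)$. Locally and modulo constants, $\theta_k$ is therefore the sum of two sequences. One is compact in $L^1$. The other is $\partial_\varphi\partial_\psi\Delta^{-1}$ applied to a cutoff of $\sigma(q_k)-P_k$. By the weak-type Calderón–Zygmund estimate, a subsequence converges modulo constants both in measure and in distributions, to the same function.

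We identify that function using the secants of Section 5.2. We have $e\cdot\partial_\varphi X\ge c'>0$. Fix a small $\tau>0$. By uniform convergence, $e\cdot(X_k(p+\tau)-X_k(p))>0$ for all $p$. By the one-dimensional maximal inequality, the same holds for all steps in $(0,\tau]$, except for $p$ in a set of vanishing measure.

Outside this set, the continuous argument $\Theta_k(p,t)$ stays in one interval of length $\pi$, independent of $p$. Hence $\theta_k-2\pi n_k\to\theta$ in measure, for some integers $n_k$. We conclude that $\partial_\psi\theta+\partial_\varphi P\ge0$, which is (2.2).

**3.** *Shocks.* At $\mathcal H^1$-almost every point we have $\mathfrak D(B_r)=O(r)$. At such a jump point with non-zero mass flux, Step 2 applies to rescaled viscous flows. It gives (2.2) for the two-state blow-up.

Orient the normal so that the mass flux $m$ is positive. Let $v^-,v^+$ be the normal velocities before and after the jump, and $v_\tau$ the common tangential velocity. Applying (5.2) to one-dimensional fields with $\rho=m/v$ and $q^2=v^2+v_\tau^2$, we find that (2.2) reads
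$$\int_{v^-}^{v^+}(\log q-\log q_\rho)\,dv\ge0 .$$
The function $v\mapsto R(q)v$ is strictly log-concave, so it exceeds $m$ between $v^-$ and $v^+$. The integrand is thus negative. Hence $v^+<v^-$, and the density increases. ∎

## References

1. K. Astala, T. Iwaniec, and G. Martin, *Elliptic partial differential equations and quasiconformal mappings in the plane*, Princeton Univ. Press, 2009.
2. M. Bae and W. Xiang, Detached shock past a blunt body, *Acta Appl. Math.* 188 (2023).
3. S.A. Chaplygin, *Gas jets* (1902), NACA Technical Memorandum 1063, 1944.
4. G.-Q. Chen, C.M. Dafermos, M. Slemrod, and D. Wang, On two-dimensional sonic-subsonic flow, *Comm. Math. Phys.* 271 (2007), 635–647.
5. G.-Q. Chen, T.P. Giron, and S.M. Schulz, The Morawetz problem for supersonic flow with cavitation, arXiv:2401.17524.
6. G.-Q. Chen, M. Slemrod, and D. Wang, Vanishing viscosity method for transonic flow, *Arch. Ration. Mech. Anal.* 189 (2008), 159–188.
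7. R. Courant and K.O. Friedrichs, *Supersonic flow and shock waves*, Interscience, 1948.
8. C.M. Dafermos, The second law of thermodynamics and stability, *Arch. Ration. Mech. Anal.* 70 (1979), 167–179.
9. A. DeSimone, R.V. Kohn, S. Müller, and F. Otto, A compactness result in the gradient theory of phase transitions, *Proc. Roy. Soc. Edinburgh A* 131 (2001), 833–844.
10. R.J. DiPerna, Convergence of approximate solutions to conservation laws, *Arch. Ration. Mech. Anal.* 82 (1983), 27–70.
11. R.J. DiPerna and P.-L. Lions, Ordinary differential equations, transport theory and Sobolev spaces, *Invent. Math.* 98 (1989), 511–547.
12. V.W. Elling, Weak-type bow shocks, arXiv:2611.28698.
13. M. Feistauer and J. Nečas, On the solvability of transonic potential flow problems, *Z. Anal. Anwend.* 4 (1985), 305–329.
14. B. Le Floch and P.G. LeFloch, An infinite family of conservation laws for perfect compressible fluids, arXiv:2610.40836.
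15. P.-L. Lions, *Mathematical topics in fluid mechanics*, Vol. 2, Oxford Univ. Press, 1998.
16. C.S. Morawetz, On a weak solution for a transonic flow problem, *Comm. Pure Appl. Math.* 38 (1985), 797–817.
17. C.S. Morawetz, On steady transonic flow by compensated compactness, *Methods Appl. Anal.* 2 (1995), 257–268.
18. F. Murat, L'injection du cône positif de $H^{-1}$ dans $W^{-1,q}$ est compacte pour tout $q<2$, *J. Math. Pures Appl.* 60 (1981), 309–322.
19. S. Osher, M. Hafez, and W. Whitlow, Entropy condition satisfying approximations for the full potential equation of transonic flow, *Math. Comp.* 44 (1985), 1–29.
20. D. Serre, La compacité par compensation pour les systèmes hyperboliques non linéaires de deux équations à une dimension d'espace, *J. Math. Pures Appl.* 65 (1986), 423–468.
21. L. Tartar, Compensated compactness and applications to partial differential equations, in *Heriot-Watt Symposium IV*, Pitman, 1979, 136–212.
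22. V.A. Vaigant and A.V. Kazhikhov, Global solutions to the potential flow equations for a compressible viscous fluid at small Reynolds numbers, *Differential Equations* 30 (1994), 935–947.
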